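\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{algorithm,algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rad}{\mathcal{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\cov}{Cov}

\title{Randomized Rounding for the Banach--Mazur Radius of $\ell_p^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  The Banach--Mazur radius of an $n$-dimensional normed space is its
  largest distance to another space of the same dimension. It equals
  $\sqrt n$ for $\ell_2^n$, and it was recently shown to be
  $O(n^{2/3})$ for $\ell_1^n$ and $\ell_\infty^n$. We prove that for
  every $1<p<\infty$ the radius of $\ell_p^n$ is
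  $n^{\frac12+\frac13|\frac1p-\frac12|}$, up to logarithmic factors.
  For $p\neq2$, both the upper and the lower bound improve by a power
  of $n$ on what follows from the cases $p=1,2,\infty$. The proofs
  adapt Nikolov's method for the largest simplex problem, which
  combines $D$-optimal designs, randomized rounding, and the
  Binet--Cauchy formula. We also show that a space with a symmetric
  basis has radius $n^{1/2+o(1)}$ only if it is within distance
  $n^{o(1)}$ of Euclidean space.
\end{abstract}

\section{Introduction}

In the Banach--Mazur radius problem we fix a real normed space $E$ of
dimension $n$, and ask how well it approximates all other spaces of
that dimension. The \emph{distance} $d(E,F)$ is the minimum of
$\|T\|\,\|T^{-1}\|$ over invertible linear maps $T:E\to F$, and the
\emph{radius} of $E$ is
\[
  \rad(E)=\max\{d(E,F):\dim F=n\}.
\]
Geometrically, $\rad(E)$ is the least $r$ such that every
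origin-symmetric convex body $K\subseteq\R^n$ satisfies
$P\subseteq K\subseteq rP$ for some linear image $P$ of the unit ball
of $E$. John's theorem solves the problem for ellipsoids. Gluskin's
construction of two spaces at distance proportional to $n$ shows that
no other shape does much better.

\begin{theorem}[\cite{John,Gluskin}]\label{thm:john}
  We have $\rad(\ell_2^n)=\sqrt n$. There is a constant $c>0$ such
  that $\rad(E)\ge c\sqrt n$ for every $n$-dimensional normed space
  $E$.
\end{theorem}

Spaces of radius $O(\sqrt n)$ are called \emph{asymptotic centers}.
They need not be close to Euclidean: Bourgain and Szarek~\cite{BS}
showed that the direct sum of an $\ell_1$ space and an $\ell_2$ space
of proportional dimensions is one. The first examples to consider
after $\ell_2^n$ are the spaces $\ell_p^n$. How does $\rad(\ell_p^n)$
grow with $n$, and is $\ell_p^n$ an asymptotic center for any
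$p\neq2$? Since $\rad(E)=\rad(E^*)$, it suffices to study $p\le2$.

\subsection{Prior Work}

Most of the literature concerns the cube, or equivalently $p=1$. This
case of the question goes back to Gr\"unbaum (see~\cite{Fri3}).
Bourgain and Szarek~\cite{BS} proved that $\rad(\ell_1^n)=o(n)$.
Szarek and Talagrand~\cite{ST} obtained the exponent $7/8$, and
Giannopoulos~\cite{Gia} the exponent $5/6$; see also~\cite{You}.
Friedland, Naor, and Youssef~\cite{FNY} recently proved that
$\rad(\ell_1^n)=O(n^{2/3})$. In the other direction, Szarek~\cite{Sza}
showed that $\rad(\ell_1^n)\ge c\sqrt n\log n$. The exponent was
raised to $5/9$ by Tikhomirov~\cite{Tik}, to $4/7$ by
Friedland~\cite{Fri1}, and to $5/8$ by Hmadi and by Friedland
(see~\cite{Fri2}). We refer to~\cite{Fri3} for the latest work on the
lower bound for the cube, and to~\cite{LS} for a general survey.

For $1<p<2$, the only estimates we know of come from comparing
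$\ell_p^n$ with $\ell_1^n$ and $\ell_2^n$:
\begin{equation}\label{eq:old}
  \max\bigl\{c\sqrt n,\ n^{1/p-1}\,\rad(\ell_1^n)\bigr\}
  \le\rad(\ell_p^n)\le
  \min\bigl\{n^{1/p},\ n^{1-1/p}\,\rad(\ell_1^n)\bigr\}.
\end{equation}
These leave a polynomial gap even if $\rad(\ell_1^n)$ is known
exactly. In particular, by~\cite{FNY}, no result on the cube can make
the left hand side exceed $O(\sqrt n)$ when $p\ge6/5$.

\subsection{Our Contribution}

We determine the exponent of growth for all $1<p<\infty$.

\begin{theorem}\label{thm:main}
  There are a constant $c>0$ and, for each $1<p<\infty$, a constant
  $C_p$, such that for all $n\ge2$
  \[
    \frac{c}{\ln n}\;n^{\frac12+\frac13\left|\frac1p-\frac12\right|}
    \ \le\ \rad(\ell_p^n)\ \le\
    C_p(\ln n)^{3/2}\;n^{\frac12+\frac13\left|\frac1p-\frac12\right|}.
  \]
\end{theorem}

In other words, the radius is
$\sqrt n\cdot d(\ell_p^n,\ell_2^n)^{1/3}$ up to logarithmic factors.
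For example, \eqref{eq:old} places $\rad(\ell_4^n)$ between $cn^{1/2}$
and $n^{3/4}$, and Theorem~\ref{thm:main} shows that it is
$n^{7/12+o(1)}$. It follows that $\ell_p^n$ is not an asymptotic
center for any $p\neq2$. We do not determine the logarithmic factors,
and we claim nothing new for $p=1,\infty$.

The lower bound method applies more widely. A normed space is
\emph{symmetric} if, in some basis, its norm is invariant under
permutations and sign changes of the coordinates. Among these spaces
there is no analogue of the example of Bourgain and Szarek.

\begin{theorem}\label{thm:sym}
  There is a constant $c>0$ such that every symmetric space $E$ of
  dimension $n\ge2$ satisfies
  $\rad(E)\ge c\sqrt n\;d(E,\ell_2^n)^{1/6}/(\ln n)^{3/2}$.
\end{theorem}

As $\rad(E)\le\sqrt n\,d(E,\ell_2^n)$ always holds, symmetric spaces
have radius $n^{1/2+o(1)}$ exactly when their distance to $\ell_2^n$
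is $n^{o(1)}$.

\subsection{Techniques}

Our starting point is Nikolov's algorithm for the largest simplex
problem~\cite{Nik}. It solves a $D$-optimal design problem, that is,
it maximizes $\det(\sum c_iv_iv_i^T)$ over weights $c_i$, and then
rounds the solution at random. The Binet--Cauchy formula expresses the
expected determinant after rounding as an elementary symmetric
polynomial, which is estimated by concavity. We use these ingredients
for both bounds. Let $1<p<2$ and $1/p+1/q=1$.

For the upper bound we take an integral $D$-optimal design in the unit
ball $K$, with slightly more than $n$ points. We delete a small random
subset of the points and put an ellipsoid in their place. This
approximates $K$ by the sum of a cross-polytope of almost full
dimension and a low dimensional ellipsoid. The statement is a relative
of the proportional Dvoretzky--Rogers factorization of~\cite{BS}; a
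determinant objective also underlies the bound for the cube
in~\cite{FNY}. Matching the ellipsoid with a coordinate subspace of
$\ell_p^n$ would give only the exponent $2/(p+2)$. To reach the right
exponent, we split off from $\ell_p^n$ a summand which is much closer
to Euclidean, while keeping the other summand an $\ell_p$ space.

For the lower bound we use a Gaussian polytope $K=GB_1^{2n}$,
following Gluskin~\cite{Gluskin} and Szarek~\cite{Sza}. As in the work
on the cube~\cite{Sza,Fri2,Fri3}, the task is to show that $(GA)^{-1}$
is large for all coefficient matrices $A$ in a certain class. In our
case the columns of $A$ can have $\ell_1$ norm as large as $n^{1/q}$.
There are too many such matrices for a union bound, so we round $A$ at
random to a sparse matrix. Sparse coefficient matrices and
Maurey's sampling argument were used for the cube
in~\cite{Tik,Fri1}. Our rounding error is too large for ordinary
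perturbation bounds on singular values, and we compare expected
determinants instead. The comparison works after adding a regularizer,
which we obtain from a fractional $D$-optimal design. For sparse
matrices the determinants are uniformly close to elementary symmetric
polynomials, and concavity finishes the proof.

\section{Preliminaries}

The letters $c,C$ denote positive absolute constants, and $C_p$
denotes a constant depending only on $p$. Their values may change
between occurrences. Since $1\le\rad(E)\le n$, we may and do assume
that $n$ exceeds a large absolute constant. By duality and
Theorem~\ref{thm:john}, we need to prove Theorem~\ref{thm:main} only
for $1<p<2$. We fix such a $p$ and put
\[
  q=\frac p{p-1},\qquad \alpha=\frac1p-\frac12=\frac12-\frac1q.
\]

We write $B_p^n$ for the unit ball of $\ell_p^n$, $\|\cdot\|_K$ for
the norm with unit ball $K$, and $\|\cdot\|_{HS}$ for the
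Hilbert--Schmidt norm. For a set $S\subseteq[N]=\{1,\ldots,N\}$, $a_S$
is the restriction of a vector $a$ to $S$, and $X_S$ consists of the
columns of a matrix $X$ with indices in $S$. The symbol $\preceq$
denotes the positive semidefinite order.

\subsection{Elementary Symmetric Polynomials}

Let $e_r(\mu)=\sum_{|S|=r}\mu^S$, where $\mu^S=\prod_{j\in S}\mu_j$.
For $\mu\ge0$ we have $r!\,e_r(\mu)\le(\sum_j\mu_j)^r$, and Newton's
inequalities give $e_{r-1}(\mu)e_{r+1}(\mu)\le e_r(\mu)^2$. For a
symmetric matrix $M$, $e_r(M)$ means $e_r$ evaluated at the
eigenvalues of $M$; it is also the sum of the $r\times r$ principal
minors. The function $\ln e_r(M)$ is concave on positive definite
matrices~\cite{ML}.

\subsection{Properties of Determinants}

For $n\times N$ matrices $X$ and $Y$, the Binet--Cauchy formula reads
$\det(XY^T)=\sum_{|S|=n}\det X_S\det Y_S$. The following consequence
is due to Matou\v sek, Nikolov, and Talwar. We include the proof,
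which rests on the same computation as the rounding analysis
in~\cite{Nik}.

\begin{lemma}[\cite{MNT}]\label{lm:gamma}
  Let $B$ be a matrix with $N$ rows, all of whose minors are at most
  $1$ in absolute value. Then $B_{ij}=\langle u_i,w_j\rangle$ for some
  $u_i,w_j\in\R^N$ with $\|u_i\|_2\le e(1+\ln N)$ and $\|w_j\|_2\le1$.
\end{lemma}
\begin{proof}
  The least possible value of $\max_i\|u_i\|_2\max_j\|w_j\|_2$ equals
  the maximum, over probability vectors $\pi$ and $\pi'$, of the sum
  of the singular values $s_1\ge s_2\ge\cdots$ of
  $\diag(\pi)^{1/2}B\diag(\pi')^{1/2}$~\cite{LSS}. Writing $B_{S,T}$
  for the submatrix with rows $S$ and columns $T$, we get from
  Binet--Cauchy that
  \[
    s_r^{2r}\le e_r(s_1^2,s_2^2,\ldots)
    =\sum_{|S|=|T|=r}\Bigl(\prod_{i\in S}\pi_i\prod_{j\in T}\pi'_j\Bigr)
    \det(B_{S,T})^2\le\frac1{(r!)^2}.
  \]
  Hence $s_r\le e/r$, and we sum over $r\le N$. Projecting the $w_j$
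  onto the span of the $u_i$ reduces the dimension to at most $N$.
\end{proof}

We also need to compare determinants with permanents.

\begin{lemma}\label{lm:per}
  Every real $r\times r$ matrix $B$ satisfies
  $\det(B)^2\le e^r\per\bigl((B_{ij}^2)_{i,j}\bigr)$.
\end{lemma}
\begin{proof}
  By continuity, assume that no entry is zero. Scaling a row or a
  column multiplies both sides by the same number. By Sinkhorn's
  theorem~\cite{Sin} we may therefore assume that $(B_{ij}^2)$ is
  doubly stochastic. Then $\det(B)^2\le1$ by Hadamard's inequality,
  and the permanent is at least $r!/r^r\ge e^{-r}$ by the theorem of
  Egorychev and Falikman~\cite{Ego,Fal}.
\end{proof}

\subsection{Random Matrices and Euclidean Subspaces}

We use the matrix Chernoff bounds in the following form.

\begin{lemma}[\cite{Tro}]\label{lm:chernoff}
  Let $Y$ be a sum of independent random positive semidefinite
  $r\times r$ matrices, each of norm at most $b$. If
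  $\E Y\succeq\mu I$, then
  $\Pr[\lambda_{\min}(Y)\le\mu/2]\le re^{-\mu/(8b)}$. If
  $\E Y\preceq\mu I$ and $t\ge6\mu$, then
  $\Pr[\lambda_{\max}(Y)\ge t]\le r2^{-t/b}$.
\end{lemma}

The next lemma combines the standard estimates for singular values
with Kashin's theorem on random subspaces of $\ell_1^{2n}$. A
\emph{Gaussian matrix} has independent standard normal entries.

\begin{lemma}[\cite{DS,Kas}]\label{lm:kashin}
  With probability tending to $1$ as $n\to\infty$, an $n\times2n$
  Gaussian matrix $G$ has the following properties. Its $n$ singular
  values lie in $[\sqrt n/3,3\sqrt n]$, and every vector $u$ in the
  kernel of $G$ or in the image of $G^T$ satisfies
  $\|u\|_2\le C\|u\|_1/\sqrt n$.
\end{lemma}

Finally, $\ell_q^r$ contains a nearly Euclidean subspace of dimension
proportional to $r^{2/q}$, and such a subspace is the range of a
projection of norm at most $C_p$. We need the dual form of this
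classical fact.

\begin{lemma}[\cite{BDGJN,FLM,Mau}]\label{lm:summand}
  For each integer $b\ge1$ there are an integer $r\le C_pb^{q/2}$ and
  a normed space $F$ with $d(\ell_p^r,\ell_2^b\oplus_pF)\le C_p$.
\end{lemma}

\section{The Upper Bound}

Throughout this section, $K\subseteq\R^n$ is an origin-symmetric
convex body.

\subsection{An Integral Design}

Fix $\tau\ge1$, and consider the following problem, in which the
number of points $N$ is also a variable:
\begin{equation}\label{eq:design}
  \text{Maximize}\quad(1+\tau)^{-N}\det\Bigl(\sum_{i=1}^Nx_ix_i^T\Bigr)
  \quad\text{subject to}\quad x_1,\ldots,x_N\in K.
\end{equation}
The determinant grows at most polynomially in $N$, so the maximum is
attained, and it is positive. Let $X$ be the $n\times N$ matrix whose
columns form an optimal solution. After a linear change of coordinates
we have $XX^T=I$, and then $P=I-X^TX$ is the orthogonal projection
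onto $\ker X$. The next lemma uses exchange arguments of the kind
familiar in design theory~\cite{Fed,MSTX}.

\begin{lemma}\label{lm:design}
  In these coordinates the following hold.
  \begin{enumerate}
  \item[(i)] $\|X^Tz\|_2^2\le\tau$ for all $z\in K$.
  \item[(ii)] $P_{ii}\le1/(1+\tau)$ for all $i$, and $N\le2n$.
  \item[(iii)] $|\det(X_S^TZ)|\le1$ whenever $S\subseteq[N]$ and $Z$
    is a matrix with $|S|$ columns, all in $K$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Adding $z$ to the design multiplies the determinant by
  $1+\|z\|_2^2=1+\|X^Tz\|_2^2$, which gives (i). Removing $x_i$
  multiplies it by $1-\|x_i\|_2^2=P_{ii}$, so $P_{ii}\le1/(1+\tau)$.
  Thus $N-n=\tr P\le N/2$, which gives (ii).

  For (iii), let $Z_\varepsilon$ be $Z$ with its columns multiplied by
  signs $\varepsilon_i$, and let $Y$ be $X$ with $X_S$ replaced by
  $Z_\varepsilon$. Binet--Cauchy, Cauchy--Schwarz, and optimality give
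  $\det(YX^T)^2\le\det(YY^T)\det(XX^T)\le1$. Also,
  \[
    \det(YX^T)=\det\bigl(I+(Z_\varepsilon-X_S)X_S^T\bigr)
    =\det\bigl(I-X_S^TX_S+X_S^TZ_\varepsilon\bigr).
  \]
  Multiplying the right hand side by $\prod_i\varepsilon_i$ and
  averaging over all signs leaves $\det(X_S^TZ)$.
\end{proof}

\subsection{The Sampling Algorithm}

Algorithm~\ref{alg:sample} turns the design into a cross-polytope and
an ellipsoid. We use it only to prove existence, and make no claim
about its running time.

\begin{algorithm}[t]
  \caption{Sampling a Cross-Polytope and an Ellipsoid}\label{alg:sample}
  \begin{algorithmic}
    \REQUIRE Origin-symmetric polytope $K\subseteq\R^n$; integer $1\le m\le n$.
    \STATE Set $\theta=m/(8n)$ and $\tau=(\ln n)^3/\theta$;
    \STATE Let $X$ be optimal for \eqref{eq:design}, and choose coordinates with $XX^T=I$;
    \STATE Form $D\subseteq[N]$ by including each index independently with probability $\theta$;
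    \STATE Let $V$ be the orthogonal complement of $\{v_D:v\in\ker X\}$ in $\R^D$;
    \ENSURE The points $x_i$ for $i\notin D$, and the restriction $Q$ of $m^{-1/2}X_D$ to $V$.
  \end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:decomp}
  Let $1\le m\le n$ be an integer. There are an integer $0\le k\le m$,
  points $x_1,\ldots,x_{n-k}\in K$, and a linear map $Q:\R^k\to\R^n$
  with $QB_2^k\subseteq K$, such that every $z\in K$ can be written as
  \[
    z=\sum_{i=1}^{n-k}y_ix_i+Qw,\qquad
    \|y\|_2\le L\sqrt{n/m},\quad\|w\|_2\le L\sqrt m,
  \]
  where $L=C(\ln n)^{3/2}$.
\end{theorem}
\begin{proof}
  At the cost of a factor $2$ in $L$, assume that $K$ is a polytope,
  and run Algorithm~\ref{alg:sample}. We claim that with positive
  probability
  \begin{align}
    |D|&\le m,\label{eq:size}\\
    \|v_D\|_2^2&\ge\tfrac\theta2\|v\|_2^2&&\text{for all }v\in\ker X,\label{eq:kernel}\\
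    \|(X^Tz)_D\|_2^2&\le36(\ln n)^3&&\text{for all }z\in K.\label{eq:body}
  \end{align}
  Since $\E|D|\le2\theta n=m/4$, \eqref{eq:size} fails with
  probability at most $1/4$. For \eqref{eq:kernel}, apply
  Lemma~\ref{lm:chernoff} on $\ker X$ to $\sum_{i\in D}P_iP_i^T$,
  where $P_i$ is the $i$-th column of $P$. The mean is $\theta I$, and
  the summands have norm $P_{ii}\le1/\tau$. So \eqref{eq:kernel} fails
  with probability at most $ne^{-\theta\tau/8}=o(1)$.

  It suffices to check \eqref{eq:body} at the vertices of $K$. By
  Lemmas~\ref{lm:design}(iii) and~\ref{lm:gamma}, there is an
  $N\times N$ matrix $U$, with rows $u_i$ of length at most $3\ln n$,
  such that each vertex $z$ has $X^Tz=Uw_z$ with $\|w_z\|_2\le1$. Put
  $\Gamma=I+U^TU/\tau$ and $f_i=\Gamma^{-1/2}u_i$. Then
  $\|f_i\|_2^2\le9(\ln n)^2$ and $\sum_if_if_i^T\preceq\tau I$. By
  Lemma~\ref{lm:chernoff},
  \[
    \sum_{i\in D}f_if_i^T\preceq18(\ln n)^3I
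  \]
  except with probability $2n\cdot2^{-2\ln n}=o(1)$. Now
  $(X^Tz)_i=\langle f_i,\Gamma^{1/2}w_z\rangle$, and
  $w_z^T\Gamma w_z\le2$ by Lemma~\ref{lm:design}(i). This gives
  \eqref{eq:body} and proves the claim.

  Fix such a set $D$. By \eqref{eq:kernel}, restriction to $D$ is
  injective on $\ker X$. Therefore $k=\dim V$ equals $|D|-(N-n)\le m$,
  and exactly $n-k$ points lie outside $D$. Identify $V$ with
  $\ell_2^k$. For $w\in V$, \eqref{eq:size} gives
  $\|Qw\|_K\le m^{-1/2}\|w\|_1\le\|w\|_2$.

  Let $z\in K$ and $a=X^Tz$, so that $z=Xa$. Choose $v\in\ker X$ with
  $(a-v)_D\in V$. The vectors $v_D$ and $(a-v)_D$ are orthogonal, so
  by \eqref{eq:body} both have length at most $6(\ln n)^{3/2}$. By
  \eqref{eq:kernel}, $\|v\|_2^2\le72\tau$, and hence
  $\|a-v\|_2\le10\sqrt\tau$. Since $z=X(a-v)$, we can take
  $y=(a-v)_{[N]\setminus D}$ and $w=\sqrt m\,(a-v)_D$.
\end{proof}

\subsection{Splitting $\ell_p^n$}

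We next find a summand of $\ell_p^n$ to match with the ellipsoid. The
argument is a finite form of Pe\l czy\'nski's decomposition method, in
the spirit of~\cite{BDGJN}.

\begin{lemma}\label{lm:split}
  For $0\le k\le n$ there is a normed space $Z=(\R^k,\|\cdot\|_Z)$
  such that $d(\ell_p^n,\ell_p^{n-k}\oplus_pZ)\le C_p$ and
  \[
    \|w\|_2\le\|w\|_Z\le\bigl(1+C_p\sqrt k\,n^{-1/q}\bigr)\|w\|_2
    \qquad\text{for all }w\in\R^k.
  \]
\end{lemma}
\begin{proof}
  Assume $k\ge1$. All direct sums below are $\ell_p$-sums. The
  distance between two such sums is at most the largest distance
  between corresponding summands.

  For $j\ge0$, cut $[k]$ into consecutive blocks of length $2^j$, the
  last possibly shorter. Let $Z_j$ be the sum of the Euclidean spaces
  on these blocks. Then $Z_0=\ell_p^k$ and $d(Z_{j-1},Z_j)\le\sqrt2$.
  Applying Lemma~\ref{lm:summand} to every block gives integers $n_j$
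  and spaces $F_j$ with
  \[
    d(\ell_p^{n_j},Z_j\oplus F_j)\le C_p,\qquad
    k\le n_j\le C_pk\,2^{j(q/2-1)}=C_pk\,2^{jq\alpha}.
  \]
  Let $J\ge0$ be the largest integer for which
  $r=n-k-n_1-\cdots-n_J$ is nonnegative. By maximality and summing a
  geometric series, $n\le C_pk\,2^{Jq\alpha}$. Consider the
  isomorphisms
  \begin{align*}
    \ell_p^n
    &\cong(Z_0\oplus\cdots\oplus Z_{J-1})\oplus Z_J\oplus F_1\oplus\cdots\oplus F_J\oplus\ell_p^r\\
    &\cong(Z_1\oplus\cdots\oplus Z_J)\oplus Z_J\oplus F_1\oplus\cdots\oplus F_J\oplus\ell_p^r\\
    &\cong\ell_p^{n-k}\oplus Z_J.
  \end{align*}
  Their distortions are at most $C_p$, $\sqrt2$, and $C_p$, regardless
  of $J$. Take $Z=Z_J$. Then
  $\|w\|_2\le\|w\|_Z\le\lceil k/2^J\rceil^\alpha\|w\|_2$, and
  \[
    \lceil k/2^J\rceil^\alpha\le1+k^\alpha2^{-J\alpha}
    \le1+C_pk^\alpha(k/n)^{1/q}=1+C_p\sqrt k\,n^{-1/q}.\qedhere
  \]
\end{proof}

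\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
  Let $F$ have unit ball $K$. Apply Theorem~\ref{thm:decomp} with
  $m=\lceil n^{\frac23(1+1/q)}\rceil$, and then Lemma~\ref{lm:split}
  with the resulting $k$. Define $T:\ell_p^{n-k}\oplus_pZ\to F$ by
  \[
    T(y,w)=\sum_iy_ix_i+n^{1/q}Qw.
  \]
  We have $\|T(y,w)\|_K\le\|y\|_1+n^{1/q}\|w\|_2$, so
  $\|T\|\le2n^{1/q}$. By Theorem~\ref{thm:decomp}, $T$ is onto, hence
  invertible. Using $\|y\|_p\le n^\alpha\|y\|_2$, the same theorem
  gives
  \[
    \|T^{-1}\|\le Ln^\alpha\sqrt{n/m}
    +Ln^{-1/q}\sqrt m\,\bigl(1+C_p\sqrt m\,n^{-1/q}\bigr).
  \]
  Since $\alpha+1/q=1/2$, we conclude that
  \[
    d(\ell_p^n,F)\le C_pL\Bigl(\frac n{\sqrt m}+\sqrt m+\frac m{n^{1/q}}\Bigr)
    \le C_pL\,n^{\frac23-\frac1{3q}}=C_pL\,n^{\frac12+\frac\alpha3}.\qedhere
  \]
\end{proof}

\section{The Lower Bound}

From now on $N=2n$, and $G$ is an $n\times N$ matrix with columns
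$g_1,\ldots,g_N$. We take $K=GB_1^N$, the convex hull of the points
$\pm g_j$. The main step is Theorem~\ref{thm:inverse}, which says that
a matrix whose columns are short, both in the norm of $K$ and in the
Euclidean norm, has a large inverse. We first prepare two estimates
for Gaussian determinants and two for randomized rounding.

\subsection{Gaussian Determinants}

If $G$ is Gaussian and $M\succeq0$, then rotation invariance and
Binet--Cauchy give $\E\det(GMG^T)=n!\,e_n(M)$. The determinant is
sharply concentrated on a logarithmic scale.

\begin{lemma}\label{lm:conc}
  Let $G$ be Gaussian, let $M\succ0$ satisfy
  $\tr M\le n^4\lambda_{\min}(M)$, and let $1\le t\le n/4$ be an
  integer. Then $\Phi=\det(GMG^T)/(n!\,e_n(M))$ satisfies
  \[
    \Pr\bigl[GG^T\succeq I\text{ and }|\ln\Phi|>21t\ln n\bigr]\le2n^{-t^2}.
  \]
\end{lemma}
\begin{proof}
  Let $G_k$ consist of the first $k$ rows of $G$, and $G'_k$ of the
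  other $r=n-k$ rows. Put $M_k=M-MG_k^T(G_kMG_k^T)^{-1}G_kM$. Almost
  surely $M_k$ has rank $N-k$, and $0\preceq M_k\preceq M$. Taking a
  Schur complement gives
  \[
    \det(GMG^T)=\det(G_kMG_k^T)\det\bigl(G'_kM_k(G'_k)^T\bigr).
  \]
  So the martingale $\Phi_k=\E[\Phi\mid G_k]$ equals
  $\det(G_kMG_k^T)\,r!\,e_r(M_k)/(n!\,e_n(M))$.

  Condition on $G_k$, and work in an orthonormal basis in which
  $M_k=\diag(\mu)$. Let $\zeta$ be the first row of $G'_k$. Given
  $\zeta$, the minor of $G'_k$ on a set $S$ of $r$ columns has mean
  square $(r-1)!\,\|\zeta_S\|_2^2$. By Binet--Cauchy,
  \[
    \frac{\Phi_{k+1}}{\Phi_k}
    =\sum_{|S|=r}\frac{\mu^S}{e_r(\mu)}\cdot\frac{\|\zeta_S\|_2^2}r.
  \]
  This is a convex combination of variables distributed as
  $\chi_r^2/r$. By Jensen's inequality, its conditional moments of
  orders $t$ and $-t$ are at most
  \[
    \E(\chi_r^2/r)^t=\prod_{l=0}^{t-1}\Bigl(1+\frac{2l}r\Bigr)\le e^{t^2/r},
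    \qquad
    \E(\chi_r^2/r)^{-t}=\prod_{l=1}^t\Bigl(1-\frac{2l}r\Bigr)^{-1}\le e^{4t^2/r},
  \]
  where the second estimate requires $r\ge4t$. Multiplying these
  bounds gives $\E\Phi^t\le n^{2t^2}$ and
  $\E\Phi_{n-4t}^{-t}\le n^{4t^2}$. By Markov's inequality,
  $\Phi\le n^{3t}$ and $\Phi_{n-4t}\ge n^{-5t}$ except with
  probability $2n^{-t^2}$.

  It remains to treat the last $4t$ rows. Let $k=n-4t$. If
  $GG^T\succeq I$, then $GMG^T\succeq\lambda_{\min}(M)I$, and the same
  holds for its Schur complement. Hence
  \[
    \frac\Phi{\Phi_k}=\frac{\det(G'_kM_k(G'_k)^T)}{(4t)!\,e_{4t}(M_k)}
    \ge\Bigl(\frac{\lambda_{\min}(M)}{\tr M}\Bigr)^{4t}\ge n^{-16t}.\qedhere
  \]
\end{proof}

The next lemma shows that adding $\eta I$ to a matrix of rank at most
$n$ raises $e_n$ much more than adding any matrix of a somewhat
smaller trace.

\begin{lemma}\label{lm:gain}
  Let $B$ be an $N\times n$ matrix with at least $n/10$ columns of
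  Euclidean length at most $2$. Let $(100/n)^2\le\eta\le1$, and let
  $\Theta\succ0$ satisfy $\tr\Theta\le n\eta/2$. Then
  \[
    e_n(BB^T+\Theta)\le e^{-n\sqrt\eta/40}\,e_n(BB^T+\eta I).
  \]
\end{lemma}
\begin{proof}
  Let $\mu_1\ge\cdots\ge\mu_N$ be the eigenvalues of $M=BB^T+\eta I$.
  Write $\mu_{-j}$ for $\mu$ without its $j$-th entry, and put
  $\kappa=e_{n-1}(\mu)/e_n(\mu)$. The gradient of $\ln e_n$ at $M$ has
  eigenvalues $e_{n-1}(\mu_{-j})/e_n(\mu)$. Each is at most $\kappa$,
  and their sum is $(N-n+1)\kappa\ge n\kappa$. By concavity,
  \[
    \ln e_n(BB^T+\Theta)-\ln e_n(M)\le\kappa\tr\Theta-n\kappa\eta\le-n\kappa\eta/2.
  \]
  So it suffices to prove $\kappa\ge1/(20\sqrt\eta)$.

  Let $\kappa_j=e_{n-2}(\mu_{-j})/e_{n-1}(\mu_{-j})$. Newton's
  inequality gives $e_{n-1}(\mu_{-j})\ge\kappa_je_n(\mu_{-j})$, so
  \[
    \kappa=\frac{e_{n-1}(\mu_{-j})+\mu_je_{n-2}(\mu_{-j})}
    {e_n(\mu_{-j})+\mu_je_{n-1}(\mu_{-j})}\ge\kappa_j.
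  \]
  Consequently,
  \begin{equation}\label{eq:marginals}
    n-1=\sum_j\frac{\mu_je_{n-2}(\mu_{-j})}{e_{n-1}(\mu)}
    =\sum_j\frac{\mu_j\kappa_j}{1+\mu_j\kappa_j}
    \le\sum_j\frac{\mu_j\kappa}{1+\mu_j\kappa}.
  \end{equation}
  Put $n_0=\lceil n/10\rceil$. The matrix $BB^T$ is a sum of two
  positive semidefinite matrices, one of rank at most $n-n_0$ and one
  of trace at most $4n_0$. By Weyl's inequalities,
  $\mu_{n-n_0+1},\ldots,\mu_n$ have average at most $5$. Also
  $\mu_j=\eta$ for $j>n$. By Jensen's inequality, the right hand side
  of \eqref{eq:marginals} is at most $n-n_0/(1+5\kappa)+n\eta\kappa$.
  Thus
  \[
    \frac1{10(1+5\kappa)}\le\eta\kappa+\frac1n.
  \]
  If $\kappa<1/(20\sqrt\eta)$, the left hand side is at least
  $0.08\sqrt\eta$ and the right hand side is at most $0.06\sqrt\eta$,
  a contradiction.
\end{proof}

\subsection{The Rounding Procedure}

We round vectors to a grid without bias, in such a way that every
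outcome has small $\ell_1$ norm.

\begin{lemma}\label{lm:round}
  For $a\in\R^N$ and $\delta>0$ there is a random vector
  $a'\in\delta\Z^N$ with $\E a'=a$ and
  $\cov(a')\preceq\delta\diag(\min\{|a_j|,\delta\})_{j=1}^N$, which
  always satisfies $\|a'-a\|_\infty\le\delta$ and
  $\|a'\|_1\le2\|a\|_1+\delta$.
\end{lemma}
\begin{proof}
  After changing signs, assume $a\ge0$. Let $r_j\in[0,\delta)$ be the
  remainder of $a_j$ modulo $\delta$. Start with the partition of
  $[N]$ into singletons, and merge two groups whenever their combined
  remainders sum to at most $\delta$. At the end at most one group has
  sum at most $\delta/2$, so there are at most $2\|r\|_1/\delta+1$
  groups. Independently in each group, select at most one index,
  taking $j$ with probability $r_j/\delta$. Let $a'$ be $a-r$ with
  $\delta$ added at each selected index. The covariance matrix is
  block diagonal, with block $\delta\diag(r_S)-r_Sr_S^T$ on the group
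  $S$, and $\|a'\|_1\le\|a\|_1+\|r\|_1+\delta$. The claims follow.
\end{proof}

We now bound the effect of rounding on a regularized determinant. The
loss depends on the share $m$ of the regularizer, which will be much
smaller than $n$.

\begin{lemma}\label{lm:noise}
  Let $X$ be an $n\times n$ matrix, let $H_0\succ0$, and put
  $H_1=XX^T+H_0$ and $m=\tr(H_1^{-1}H_0)$. Let $\Xi$ be a random
  $n\times n$ matrix with independent columns of mean zero and
  covariances $\Sigma_1,\ldots,\Sigma_n$. Then
  \begin{equation}\label{eq:noise-lower}
    \E\det\bigl((X+\Xi)(X+\Xi)^T+H_0\bigr)\ge\det H_1.
  \end{equation}
  If $\Sigma_i\preceq H_0$ and $\tr(H_1^{-1}\Sigma_i)\le1/6$ for all
  $i$, then also
  \begin{equation}\label{eq:noise-upper}
    \E\det\bigl((X+\Xi)(X+\Xi)^T+H_0\bigr)\le e^{23m}\det H_1.
  \end{equation}
\end{lemma}
\begin{proof}
  The determinant is the sum of the squared maximal minors of
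  $[X+\Xi,\ H_0^{1/2}]$. By independence of the columns, the mean of
  each minor is the corresponding minor of $[X,\ H_0^{1/2}]$. So
  \eqref{eq:noise-lower} follows from Jensen's inequality.

  For \eqref{eq:noise-upper}, we may apply any invertible linear map
  to the columns, transforming $H_0$ accordingly. First arrange that
  $H_1=I$. Then use the polar decomposition to make $X$ symmetric and
  positive semidefinite by an orthogonal map. Now $H_0=I-X^2$ has
  trace $m$, and $J=I-X$ satisfies $0\preceq J\preceq H_0\preceq I$.
  Put $Y=I+\Xi$, so that $X+\Xi=Y-J$. Since $(Y+I)J(Y+I)^T\succeq0$,
  \[
    (Y-J)(Y-J)^T+H_0\preceq YY^T+YJY^T+J+J^2+H_0\preceq M+YJY^T,
  \]
  where $M=YY^T+3H_0$. As $Y^TM^{-1}Y\preceq I$, the determinant of
  the right hand side is at most $\det(I+J)\det M\le e^m\det M$. It
  remains to show that $\E\det M\le e^{22m}$.

  Let $R=(3H_0)^{1/2}$. By Binet--Cauchy, $\det M$ is the sum of
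  $\det[Y_{[n]\setminus U},\,R_V]^2$ over $U,V\subseteq[n]$ with
  $|U|=|V|$. Expand each of these determinants according to the set
  $S\subseteq[n]\setminus U$ of columns taken from $\Xi$ rather than
  from $I$. Terms with different $S$ are orthogonal in $L_2$. Thus
  \[
    \E\det M=\sum_{S,U,V}\E\det(B_{S,U,V})^2,
  \]
  where $B_{S,U,V}$ consists of the rows $S\cup U$ of
  $[\Xi_S,\,R_V]$. Apply Lemma~\ref{lm:per} to each term. A term of
  the permanent uses each column once, so its mean is a product of
  second moments.

  Such a term matches the rows $S\cup U$ with the columns of
  $[\Xi_S,\,R_V]$. Draw an arc $i\to k$ if row $k$ is matched with
  column $i$ of $\Xi$. All in-degrees and out-degrees are at most one.
  We obtain a partition of $S\cup U$ into directed cycles and paths,
  either of which may have a single vertex. This graph determines $S$
  and $U$, and the rows matched with columns of $R$ are the first
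  vertices of the paths. Summing over the column of $R$ matched with
  row $k$ contributes at most $\sum_jR_{kj}^2=3(H_0)_{kk}$.

  Give the arc $i\to k$ the weight $e(\Sigma_i)_{kk}$. Give a cycle
  the product of its arc weights, and a path starting at $k$ the
  product of its arc weights times $3e(H_0)_{kk}$. We have shown that
  $\E\det M$ is at most the sum, over families of vertex-disjoint
  paths and cycles, of the product of their weights. This is at most
  $e^\omega$, where $\omega$ is the total weight of all paths and
  cycles.

  The arcs leaving $i$ have total weight $e\tr\Sigma_i\le1/2$. Hence
  the paths starting at $k$ have total weight at most
  $3e(H_0)_{kk}\sum_{l\ge0}2^{-l}=6e(H_0)_{kk}$. Every arc entering
  $k$ has weight at most $e(H_0)_{kk}$, so in the same way the cycles
  through $k$ have total weight at most $2e(H_0)_{kk}$. Summing over
  $k$ gives $\omega\le8em\le22m$.
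\end{proof}

\subsection{A Lower Bound on the Inverse}

\begin{theorem}\label{thm:inverse}
  For every $1\le\beta\le\sqrt n$ there is a matrix $G$ with the
  properties in Lemma~\ref{lm:kashin} such that the following holds
  for $K=GB_1^N$. Let $X$ be an invertible $n\times n$ matrix whose
  columns satisfy $\sum_i\|x_i\|_K^2\le n\beta^2$, and satisfy
  $\|x_i\|_2\le\sqrt n$ for at least $n/10$ indices $i$. Then
  \[
    \|X^{-1}\|_{HS}\ge c\Bigl(\frac n{\beta^2\ln^2n}\Bigr)^{1/6}.
  \]
\end{theorem}
\begin{proof}
  Define
  \[
    s=\frac1{200}\Bigl(\frac n{\beta^2\ln^2n}\Bigr)^{1/3},\quad
    \rho=s^{-2},\quad W=N\rho,\quad
    \Lambda=\lceil e^{24}\rceil,\quad\eta=12\Lambda\rho.
  \]
  We must show that $\|X^{-1}\|_{HS}^2\ge cs$. The $i$-th row of
  $X^{-1}$ has length at least $1/\|x_i\|_2$, so
  $\|X^{-1}\|_{HS}^2\ge1/10$. This settles the case $s^2\le12\Lambda$.
  We may therefore assume $\eta\le1$. Note that then $1\le s^2\le n$
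  and $\eta\ge(100/n)^2$.

  \medskip\noindent\emph{Choice of $G$.}
  For each integer $\sigma\in[s,s^2+1]$, let $\mathcal M_\sigma$ be
  the set of matrices $BB^T+\Theta$ of the following form.
  \begin{itemize}
  \item $B$ is $N\times n$. For some positive integers
    $b_1,\ldots,b_n$ with $\sum_ib_i^2\le4n\beta^2$, the $i$-th column
    of $B$ lies in $(6\sigma b_i)^{-1}\Z^N$ and has $\ell_1$ norm at
    most $3b_i$.
  \item $\Theta$ is diagonal, and its diagonal entries are positive
    integer multiples of $\rho$ not exceeding $n$.
  \end{itemize}
  There are at most $(2N+1)^r$ vectors in $\Z^N$ with $\ell_1$ norm at
  most $r$. Counting the choices of the $b_i$, of $B$, and of
  $\Theta$, we get
  \[
    |\mathcal M_\sigma|\le(2n)^n(4n+1)^{72\sigma n\beta^2}n^{4n}\le n^{t_\sigma^2-2},
    \qquad\text{where }t_\sigma=\lceil13\beta\sqrt{\sigma n}\rceil.
  \]
  We have $t_\sigma\le n/4$, because
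  $\beta^2\sigma\le2\beta^2s^3\le2n/200^3$. Each
  $M\in\mathcal M_\sigma$ has $\tr M\le38n^2$ and
  $\lambda_{\min}(M)\ge1/n$. There are at most $n$ values of $\sigma$.
  By Lemma~\ref{lm:conc} and a union bound, we can fix $G$ with the
  properties in Lemma~\ref{lm:kashin} such that
  \begin{equation}\label{eq:uniform}
    n^{-21t_\sigma}\le\frac{\det(GMG^T)}{n!\,e_n(M)}\le n^{21t_\sigma}
    \qquad\text{for all $\sigma$ and all }M\in\mathcal M_\sigma.
  \end{equation}

  \medskip\noindent\emph{The coefficient matrix.}
  Let $X$ be as in the theorem. Write $x_i=Ga_i$ with
  $\|a_i\|_1=\|x_i\|_K$, and let $\hat a_i$ be the solution of
  $G\hat a_i=x_i$ of least Euclidean length. Then
  $\|\hat a_i\|_2\le3\|x_i\|_2/\sqrt n$. The vector $a_i-\hat a_i$
  lies in $\ker G$ and has $\ell_1$ norm at most
  $2\|\hat a_i\|_1\le2\sqrt N\|\hat a_i\|_2$. By
  Lemma~\ref{lm:kashin}, $\|a_i\|_2\le C\|x_i\|_2/\sqrt n$. After
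  dividing $X$ by an absolute constant, we thus have $X=GA$, where
  \[
    \sum_i\|a_i\|_1^2\le n\beta^2,\qquad
    \|a_i\|_2\le1\text{ for at least $n/10$ indices $i$}.
  \]

  \medskip\noindent\emph{The design.}
  Let $\Theta_*=\diag(\theta_1,\ldots,\theta_N)$ be an optimal
  solution of
  \[
    \text{Maximize}\quad
    \ln\det\Bigl(XX^T+\rho GG^T+\sum_j\theta_jg_jg_j^T\Bigr)
    \quad\text{subject to}\quad\theta\ge0,\ \ \sum_j\theta_j=W.
  \]
  Put $H=XX^T+G(\rho I+\Theta_*)G^T$ and
  $\lambda=\max_jg_j^TH^{-1}g_j$. The partial derivatives of the
  objective are the numbers $g_j^TH^{-1}g_j$. By optimality they equal
  $\lambda$ whenever $\theta_j>0$, so
  \begin{equation}\label{eq:kkt}
    \tr(H^{-1}G\Theta_*G^T)=W\lambda.
  \end{equation}
  Since $H\succeq\rho g_jg_j^T$, we have $\lambda\le s^2$. Hence
  $\sigma=\lceil\max\{\lambda,s\}\rceil$ is one of the integers
  considered above. Write $t=t_\sigma$.

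  Round each $\theta_j$ up to a multiple of $\rho$, call the resulting
  diagonal matrix $\bar\Theta$, and put
  $\Theta=\rho I+\Lambda\bar\Theta$. Then
  $\tr\Theta\le3\Lambda W=n\eta/2$. The eigenvalues of
  $H^{-1}G\Theta_*G^T$ lie in $[0,1]$, and on that interval
  $\ln(1+(\Lambda-1)x)\ge x\ln\Lambda$. By \eqref{eq:kkt},
  \begin{equation}\label{eq:chain1}
    \det(XX^T+G\Theta G^T)\ge\det\bigl(H+(\Lambda-1)G\Theta_*G^T\bigr)
    \ge e^{24W\lambda}\det H.
  \end{equation}

  \medskip\noindent\emph{Rounding.}
  Let $b_i=\lceil\|a_i\|_1\rceil\ge1$ and $\delta_i=1/(6\sigma b_i)$.
  Then $\sum_ib_i^2\le4n\beta^2$. Apply Lemma~\ref{lm:round}
  independently to each $a_i$, with step $\delta_i$, and let $B$ have
  the rounded vectors $a'_i$ as columns. In every outcome,
  $\|a'_i\|_1\le3b_i$ and $\|a'_i-a_i\|_2^2\le4\delta_ib_i\le1$.
  Therefore $B$ satisfies the hypothesis of Lemma~\ref{lm:gain}, and
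  both $BB^T+\Theta$ and $BB^T+\eta I$ belong to $\mathcal M_\sigma$.
  Also $n\sqrt\eta/40\ge2n/s=Ws$. By Lemma~\ref{lm:gain} and
  \eqref{eq:uniform}, every outcome satisfies
  \[
    \det\bigl(G(BB^T+\Theta)G^T\bigr)
    \le n^{42t}e^{-Ws}\det\bigl(G(BB^T+\eta I)G^T\bigr).
  \]
  Put $H_0=G(\eta I+\Theta_*)G^T$ and $\Xi=G(B-A)$. We take
  expectations, using \eqref{eq:noise-lower} on the left and
  $\eta GG^T\preceq H_0$ on the right, and obtain
  \begin{equation}\label{eq:chain2}
    \det(XX^T+G\Theta G^T)
    \le n^{42t}e^{-Ws}\;\E\det\bigl((X+\Xi)(X+\Xi)^T+H_0\bigr).
  \end{equation}

  We check the hypotheses of \eqref{eq:noise-upper}. The matrix
  $H_1=XX^T+H_0$ satisfies $H\preceq H_1\preceq H+\eta GG^T$. By
  Lemma~\ref{lm:round} and the choice of $\sigma$,
  \[
    \Sigma_i\preceq\delta_i^2GG^T\preceq\rho GG^T\preceq H_0,\qquad
    \tr(H_1^{-1}\Sigma_i)\le\delta_i\lambda\|a_i\|_1\le1/6.
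  \]
  Let $y=\eta\|X^{-1}G\|_{HS}^2$. As $H\succeq XX^T$, we have
  $\eta\tr(H^{-1}GG^T)\le y$. Hence $\det H_1\le e^y\det H$, and
  $\tr(H_1^{-1}H_0)\le W\lambda+y$ by \eqref{eq:kkt}. So
  \eqref{eq:noise-upper} gives
  \begin{equation}\label{eq:chain3}
    \E\det\bigl((X+\Xi)(X+\Xi)^T+H_0\bigr)\le e^{23W\lambda+24y}\det H.
  \end{equation}

  \medskip\noindent\emph{Comparison.}
  Together, \eqref{eq:chain1}, \eqref{eq:chain2}, and
  \eqref{eq:chain3} imply
  \[
    W(\lambda+s)\le42t\ln n+24y.
  \]
  The left hand side is at least $W\sigma/2$. Using
  $t\le14\beta\sqrt{\sigma n}$, $W=2n/s^2$, and $\sigma\ge s$, we find
  \[
    \frac{42t\ln n}{W\sigma}\le\frac{294\,\beta s^{3/2}\ln n}{\sqrt n}
    =\frac{294}{200^{3/2}}<\frac14.
  \]
  Therefore $y\ge W\sigma/96\ge Ws/96$. On the other hand,
  $y\le9n\eta\|X^{-1}\|_{HS}^2=54\Lambda W\|X^{-1}\|_{HS}^2$. It
  follows that $\|X^{-1}\|_{HS}^2\ge cs$.
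\end{proof}

\subsection{From Inverses to Distances}

To apply Theorem~\ref{thm:inverse}, we relate operator norms to the
Euclidean lengths of rows and columns.

\begin{lemma}\label{lm:lengths}
  Let $G$ have the properties in Lemma~\ref{lm:kashin}, and let $E$ be
  $\R^n$ with a norm that is invariant under sign changes. Suppose
  that $T:E\to(\R^n,\|\cdot\|_K)$ has $\|T\|=1$ and $\|T^{-1}\|=d$.
  Let $w_i$ be the Euclidean length of the $i$-th row of $T^{-1}$, and
  $h_i$ that of the $i$-th column of $T$. Then
  \[
    \|w\|_E\le Cd,\qquad\|h\|_{E^*}\le C\sqrt{n\ln n}.
  \]
\end{lemma}
\begin{proof}
  By Lemma~\ref{lm:kashin}, $\|G^Tu\|_1\ge cn\|u\|_2$ for every
  $u\in\R^n$. Applied to the rows of $T^{-1}$, this says that
  $w\le\frac CN\sum_j|T^{-1}g_j|$ coordinatewise. The first bound
  follows from the triangle inequality. For the second, let $\zeta$ be
  a standard Gaussian vector in $\R^n$. Coordinatewise,
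  $h=\sqrt{\pi/2}\,\E|T^T\zeta|$. Since $\|g_j\|_2\le3\sqrt n$,
  \[
    \|h\|_{E^*}\le C\,\E\|T^T\zeta\|_{E^*}
    \le C\,\E\max_j|\langle\zeta,g_j\rangle|\le C\sqrt{n\ln n}.\qedhere
  \]
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
  Take $K$ from Theorem~\ref{thm:inverse} with $\beta=n^{1/q}$. Let
  $T,d,w,h$ be as in Lemma~\ref{lm:lengths} with $E=\ell_p^n$. Define
  a diagonal matrix $\Delta$ by
  $\Delta_{ii}=(w_i/\|w\|_p)^{p\alpha}$, so that
  $\sum_i\Delta_{ii}^{1/\alpha}=1$. As $2p\alpha=2-p$,
  \[
    \|(T\Delta)^{-1}\|_{HS}^2=\sum_iw_i^2/\Delta_{ii}^2=\|w\|_p^2\le Cd^2.
  \]
  The $i$-th column of $T\Delta$ has $K$-norm at most $\Delta_{ii}$
  and Euclidean length $\Delta_{ii}h_i$. H\"older's inequality, with
  $\alpha+1/q=1/2$, gives
  \[
    \sum_i\Delta_{ii}^2\le n^{2/q}=\beta^2,\qquad
    \sum_i\Delta_{ii}^2h_i^2\le\|h\|_q^2\le Cn\ln n.
  \]
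  In particular, at least half of the columns have Euclidean length at
  most $C\sqrt{\ln n}$. So $X=c\sqrt{n/\ln n}\;T\Delta$ satisfies the
  hypotheses of Theorem~\ref{thm:inverse} if $c$ is small enough. We
  get
  \[
    Cd\sqrt{\frac{\ln n}n}\ge\|X^{-1}\|_{HS}\ge\frac{c\,n^{\alpha/3}}{(\ln n)^{1/3}}.
  \]
  Thus $d\ge cn^{1/2+\alpha/3}/(\ln n)^{5/6}$ for every $T$, which
  implies the stated bound.
\end{proof}

\section{Symmetric Spaces}

Let $E$ be a symmetric space on $\R^n$, let $1_k$ be the indicator
vector of $[k]$, and put $\phi(k)=\|1_k\|_E/\sqrt k$. Averaging over
permutations and signs shows that $\|1_k\|_E\|1_k\|_{E^*}=k$. So the
corresponding function for $E^*$ is $1/\phi$. Since both $\|1_k\|_E$
and $\|1_k\|_{E^*}$ are nondecreasing in $k$,
\begin{equation}\label{eq:phi}
  \sqrt{k/l}\le\phi(l)/\phi(k)\le\sqrt{l/k}\qquad\text{for }k\le l.
\end{equation}
For $\ell_p^n$ we used that coordinate vectors have small norm. In
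general, we pass to an orthonormal basis of vectors that are spread
over about $k$ coordinates.

\begin{lemma}\label{lm:sym}
  Let $k\le n$ be a power of two, and let $b=\phi(n)/\phi(k)$. Then
  $\rad(E)\ge c\sqrt n\,b^{1/3}/(\ln n)^{4/3}$.
\end{lemma}
\begin{proof}
  By Theorem~\ref{thm:john} we may assume $b\ge10$. Put
  $\beta=\sqrt n/b$. By \eqref{eq:phi}, $1\le k\le\beta^2\le n/100$.
  Take $K$ from Theorem~\ref{thm:inverse}, and let $T,d,w,h$ be as in
  Lemma~\ref{lm:lengths}. Order the coordinates so that $w$ is
  nonincreasing. Lemma~\ref{lm:lengths} gives
  \begin{equation}\label{eq:w}
    w_i\le Cd/(\sqrt i\,\phi(i)).
  \end{equation}
  Together with \eqref{eq:phi}, it also shows that fewer than $n/4$ of
  the $h_i$ exceed $C\phi(n)\sqrt{\ln n}$. By permuting the indices
  above $n/2$, we can ensure that $h_i\le C\phi(n)\sqrt{\ln n}$ for
  all $i>3n/4$. This changes only the constant in \eqref{eq:w}.

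  Cut $\{1,\ldots,k-1\}$ into the blocks $[2^j,2^{j+1})$, and cut
  $\{k,\ldots,n\}$ into consecutive blocks with lengths in $[k,2k)$.
  Indices in the same block differ by a factor of at most $3$. Let $O$
  be a block diagonal orthogonal matrix whose entries on a block $S$
  are at most $\sqrt{2/|S|}$ in absolute value; discrete cosine
  matrices have this property. Let $\Delta$ be diagonal, with value
  $1/\phi(\min S)$ on the block $S$. Put $X_0=T\Delta O$. By
  \eqref{eq:phi} and \eqref{eq:w},
  \[
    \|X_0^{-1}\|_{HS}^2=\sum_iw_i^2/\Delta_{ii}^2\le Cd^2\ln n.
  \]

  For $i$ in the block $S$, the $i$-th column of $X_0$ has $K$-norm at
  most $\sqrt2\,\phi(|S|)/\phi(\min S)$. This equals $\sqrt2$ if
  $i<k$. If $i\ge k$, it is at most
  $C\phi(k)/\phi(i)\le C\beta/\sqrt i$ by \eqref{eq:phi}. The squares
  of the $K$-norms therefore sum to at most $C\beta^2\ln n$.

  The blocks contained in $(3n/4,n]$ cover at least $n/5$ indices.
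  Multiplication by $O$ preserves the sum of the squared Euclidean
  lengths of the columns in each block. So on these indices the
  average squared length is at most $C\ln n$, and at least $n/10$
  columns of $X_0$ have length at most $C\sqrt{\ln n}$. Applying
  Theorem~\ref{thm:inverse} to $X=c\sqrt{n/\ln n}\,X_0$ gives
  $Cd\ln n/\sqrt n\ge c(b/\ln n)^{1/3}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
  Let $b_*$ be the largest of the ratios $\phi(n)/\phi(k)$ and
  $\phi(k)/\phi(n)$, over powers of two $k\le n$. Applying
  Lemma~\ref{lm:sym} to $E$ or to $E^*$ gives
  $\rad(E)\ge c\sqrt n\,b_*^{1/3}/(\ln n)^{4/3}$. For
  $x_1\ge\cdots\ge x_n\ge0$, splitting into dyadic blocks and using
  Cauchy--Schwarz yields
  \[
    \|x\|_E\le\sum_{2^j\le n}x_{2^j}2^{j/2}\phi(2^j)
    \le Cb_*\phi(n)\sqrt{\ln n}\,\|x\|_2.
  \]
  By symmetry, the resulting bound holds for all $x$. The same bound
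  holds in $E^*$, with $1/\phi(n)$ in place of $\phi(n)$. Hence
  $d(E,\ell_2^n)\le Cb_*^2\ln n$, and the theorem follows.
\end{proof}

\section{Conclusion}

For $1<p<\infty$, the Banach--Mazur radius of $\ell_p^n$ is
$\sqrt n\,d(\ell_p^n,\ell_2^n)^{1/3}$ up to logarithmic factors. The
upper bound comes from sampling an integral design. The lower bound
comes from a fractional design that makes determinants stable under
randomized rounding.

The logarithmic gap in Theorem~\ref{thm:main} remains open. We
conjecture that for fixed $1<p<\infty$ no logarithmic factor is needed
on either side. We also do not know whether the exponent $1/6$ in
Theorem~\ref{thm:sym} can be raised to $1/3$, which by
Theorem~\ref{thm:main} would be the best possible. A further question
is whether the upper bound
$n^{1/2+o(1)}d(E,\ell_2^n)^{1/3}$ holds for every symmetric space $E$.

\end{document}
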